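\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\p{\partial}
\def\dif{{\rm d}}
\def\e{{\rm e}}
\def\mE{{\mathbb E}}
\def\mH{{\mathbb H}}
\def\mN{{\mathbb N}}
\def\mP{{\mathbb P}}
\def\mR{{\mathbb R}}
\def\mT{{\mathbb T}}
\def\sA{{\mathscr A}}
\def\sB{{\mathscr B}}
\def\sC{{\mathscr C}}
\def\sF{{\mathscr F}}
\def\sL{{\mathscr L}}
\def\sR{{\mathscr R}}
\def\fe{{\mathfrak e}}
\def\fm{{\mathfrak m}}
\allowdisplaybreaks

\begin{document}
\title[Quasilinear systems with white noise]{Weak well-posedness for quasilinear parabolic systems with white noise and non-local drift}
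\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish existence and uniqueness in law, up to explosion, for the following system on the circle driven by space-time white noise:
$$
\p_tu=\p_x^2\Phi(u)+\sL g(t,x,u)+\sigma(t,x,u)\dot W.
$$
Here $\nabla\Phi$ is parabolic, $\sigma$ is non-degenerate, and both are H\"older continuous of any positive order. The operator $\sL$ has order $\alpha<2$, and $g$ is H\"older continuous of order $\zeta>(2\alpha-3)^+$. The threshold $2\alpha-3$ is sharp. For scalar or semilinear equations the solution is global and its semigroup satisfies a gradient estimate. We also confirm Priola's prediction that, for drifts which do not act pointwise, uniqueness can fail for every $\alpha>1$.
\end{abstract}
\maketitle

\section{Introduction}

A non-degenerate diffusion in $\mR^d$ with H\"older coefficients is unique in law (see \cite{SV}). One way to see this is to freeze the principal coefficients and to treat the rest of the generator, local or not, as a perturbation in Duhamel's formula. In one space dimension, an infinite-dimensional counterpart of such a diffusion is
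\begin{equation}\label{eq:scalar}
\p_tu=\p_x\big(a(u)\p_xu\big)+\p_xh(u)+\sigma(u)\dot W,
\end{equation}
where $\dot W$ is space-time white noise. It has two principal coefficients, $a$ and $\sigma$, and its solutions are not differentiable in $x$. One may ask whether H\"older continuity and non-degeneracy of $a$ and $\sigma$ still determine the law, and how singular the remaining drift is allowed to be.

We answer both questions for the system
\begin{equation}\label{eq:main}
\p_tu=\p_x^2\Phi(u)+\sum_{i=1}^{i_0}\sL_i\,g_i(t,x,u)+\sigma(t,x,u)\dot W,\qquad u(0)=u_0,
\end{equation}
where $x\in\mT:=\mR/2\pi\mathbb Z$, and $u$ and $\dot W$ have $N\geq1$ components. For $N=1$, $\Phi'=a$ and $\sL_1=\p_x$, this is \eqref{eq:scalar}. For $N\geq2$ it is a cross-diffusion system, which in general has neither a comparison principle nor a monotone drift. For $\Phi(u)=u$ and $\sL_1=(-\Delta)^{\alpha/2}$, it is a Burgers type equation, called critical if $\alpha=1$ and supercritical if $\alpha>1$.

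Let $\Delta_j$, $j\geq0$, be the Littlewood--Paley blocks (see Section \ref{s:basic}). Our assumptions involve constants $c_1\geq1$ and $\beta\in(0,1)$.
\begin{enumerate}
\item[{\bf (H$^\Phi$)}] $\Phi\in C^1(\mR^N;\mR^N)$, every eigenvalue of $\nabla\Phi(y)$ has real part at least $c_1^{-1}$, and
$$
|\nabla\Phi(y)|\leq c_1,\qquad|\nabla\Phi(y)-\nabla\Phi(y')|\leq c_1|y-y'|^\beta.
$$
\item[{\bf (H$^\sigma$)}] $\sigma$ is a continuous function with values in the invertible $N\times N$ matrices, and
$$
|\sigma|+|\sigma^{-1}|\leq c_1,\qquad|\sigma(t,x,y)-\sigma(t,x,y')|\leq c_1|y-y'|^\beta.
$$
\item[{\bf (H$^g$)}] $\sL_i$ is a real convolution operator of order $\alpha_i\in[0,2)$, in the sense that the kernel of $\sL_i\Delta_j$ has $L^1$-norm at most $c_12^{j\alpha_i}$. The function $g_i$ is continuous, $|g_i|\leq c_1$, and for some $\zeta_i\in(0,1)$,
$$
|g_i(t,x,y)-g_i(t,x',y')|\leq c_1\big(|x-x'|^{1/2}+|y-y'|\big)^{\zeta_i}.
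$$
\end{enumerate}
The identity, $\p_x$ and $(-\Delta)^{\alpha/2}$ have orders $0$, $1$ and $\alpha$, respectively.

A \emph{solution} of \eqref{eq:main} consists of a filtered probability space satisfying the usual conditions, a white noise $W$ for this filtration, a stopping time $\fe>0$, and an adapted continuous field $u$ on $[0,\fe)\times\mT$, such that almost surely:
\begin{enumerate}[\rm (S1)]
\item for $t<\fe$, \eqref{eq:main} holds in the It\^o sense when tested against trigonometric polynomials;
\item on each compact subset of $[0,\fe)\times\mT$, $u$ is H\"older continuous of some positive order;
\item if $\fe<\infty$, then $u(t)$ has no uniform limit as $t\uparrow\fe$.
\end{enumerate}
From time $\fe$ on, $u$ stays at a cemetery point, where all coefficients and test functions vanish. We write $\|\cdot\|_\mu$ for the norm of the H\"older space $C^\mu=C^\mu(\mT;\mR^N)$.

Our main result reads as follows.

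\begin{theorem}\label{t:main}
Suppose that {\bf (H$^\Phi$)}, {\bf (H$^\sigma$)} and {\bf (H$^g$)} hold with
\begin{equation}\label{eq:sub}
\zeta_i>2\alpha_i-3,\qquad i=1,\dots,i_0.
\end{equation}
There is a $\kappa\in(\frac14,\frac12)$, depending only on the exponents, such that the following hold for every $u_0\in C^\kappa$.
\begin{enumerate}[\rm (1)]
\item (Existence) Equation \eqref{eq:main} has a solution.
\item (Uniqueness) The law of $(u,\fe)$ is the same for all solutions.
\end{enumerate}
If $N=1$, or if $\Phi$ is affine, then also:
\begin{enumerate}[\rm (1)]
\setcounter{enumi}{2}
\item (Conservativeness) $\fe=\infty$ almost surely, and {\rm (S2)} may be dropped from the definition of a solution.
\item (Gradient estimate) The solution is a Markov process. There are $C,q>0$ such that its transition operators satisfy
\begin{equation}\label{eq:grad}
|P_{t,T}F(v)-P_{t,T}F(v')|\leq CR^q\|F\|_\infty\|v-v'\|_{L^1}
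\end{equation}
for all bounded Borel $F$, whenever $R\geq1\vee\|v\|_\kappa\vee\|v'\|_\kappa\vee(T-t)^{-1}$.
\end{enumerate}
\end{theorem}

For $\alpha_i\leq3/2$, condition \eqref{eq:sub} admits every positive $\zeta_i$. The next theorem shows that \eqref{eq:sub} is sharp, and that it matters that $g_i$ acts pointwise.

\begin{theorem}\label{t:sharp}
Let $N=1$, $\Phi(u)=u$, $\sigma=1$ and $u_0=0$.
\begin{enumerate}[\rm (i)]
\item Let $\alpha\in(\frac32,2)$ and $0<\zeta<2\alpha-3$. There is a $g$ satisfying {\bf (H$^g$)} with exponent $\zeta$ such that
$$\p_tu=\p_x^2u+(-\Delta)^{\alpha/2}g(t,x,u)+\dot W$$
has two global solutions with different laws.
\item Let $\alpha\in(1,2)$ and $0<\zeta<\alpha-1$. There is a bounded $\zeta$-H\"older map $G:L^2(\mT)\to L^2(\mT)$ such that
$$\p_tu=\p_x^2u+(-\Delta)^{\alpha/2}G(u)+\dot W$$
has two mild solutions with different laws.
\end{enumerate}
\end{theorem}

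For the equation with which we began, Theorem \ref{t:main} gives the following.

\begin{corollary}
Let $a,h,\sigma:\mR\to\mR$ be bounded and H\"older continuous of any positive order, with $\inf a>0$ and $\inf\sigma>0$. For every $u_0\in C^{1/2}$, equation \eqref{eq:scalar} has a global continuous solution, and this solution is unique in law.
\end{corollary}

\begin{remark}
We do not decide the endpoint $\zeta=2\alpha-3$. Nor do we treat initial data rougher than $C^\kappa$, or exclude explosion for quasilinear systems with $N\geq2$.
\end{remark}

Uniqueness for equations with white noise and H\"older coefficients has mostly been studied for $\Phi(u)=u$. For scalar equations, Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\beta>3/4$, and Li, Xiong and Yang \cite{LXY} reached $\beta=3/4$. Below $3/4$, uniqueness can fail if $\sigma$ has a zero \cite{MMP}. Bass and Perkins \cite{BP} obtained uniqueness in law for non-degenerate coefficients that depend on smooth averages of $u$. For pointwise non-degenerate $\sigma$, Han proved uniqueness in law for $\beta>3/4$ in \cite{H1}, for $\beta>2/3$ in \cite{H2}, and very recently for all $\beta>0$ in \cite{H3}. The scalar case $\Phi(u)=u$, $g_i=0$ of our uniqueness statement is therefore due to him.

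For drifts that contain derivatives, Priola \cite{P1,P2} proved uniqueness in law with additive noise at the critical order $\alpha=1$, for every $\zeta>0$; see also \cite{BOS,ABOS}. He left the supercritical range open and predicted that uniqueness fails there for some H\"older drift \cite[Remark 4]{P2}. Han \cite{H1} then proved uniqueness for $\zeta>\alpha/2$ and $\beta>3/4$. These two authors allow general maps of a Hilbert space. Theorem \ref{t:sharp}(ii) confirms the prediction in that generality. For pointwise drifts, we replace $\alpha/2$ by the sharp value $(2\alpha-3)^+$, which is smaller for every $\alpha\in(0,2)$.

Less is known when $\Phi$ is nonlinear. Additive white noise and monotone $\Phi$ were studied by Otto and Weber \cite{OW1}, and Lipschitz coefficients with spatially regular noise by Hofmanov\'a and Zhang \cite{HZ}. For multiplicative white noise, Dareiotis, Gerencs\'er and Gess \cite{DGG} constructed solutions of porous medium equations, without uniqueness. The pathwise theories \cite{OW2,GH,BGN} reach more singular equations but need several derivatives of the coefficients. We know of no earlier uniqueness theorem for \eqref{eq:scalar} in which both $a$ and $\sigma$ are merely H\"older continuous.

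Our starting point is the work of Chen, Hu, Xie and Zhang \cite{CHXZ} on diffusion operators with jumps. They freeze the H\"older principal coefficients and put the lower order terms into Duhamel's formula. Gradient and fractional derivative estimates then show that each use of the formula costs a factor which vanishes with the length of the time interval. We apply this scheme to the backward Kolmogorov equation of \eqref{eq:main}. If $U(t,v)$ solves that equation, its gradient in $v$ is a function of $x$. We bound slightly more than $3/2$ derivatives of this function, together with the diagonal of the Hessian of $U$.

There is no heat kernel in our setting, so the $3P$-inequalities of \cite{CHXZ} need a substitute. We transport a small bump in the initial datum by the frozen kernel, and feed it into the equation as a force at time scale $\tau$. By Girsanov's theorem, the outcome is a smooth function of the amplitude of the bump. By Duhamel's formula, the outcomes at scales $\tau$ and $2\tau$ differ by the space-time volume of the bump, times a positive power of $\tau$, times the unknown derivative bound. The volume factor appears because the coefficients act pointwise. Interpolating and summing over dyadic $\tau$ closes the estimate. Exchanging a change of initial datum for a change of measure is an old device; see \cite{ATW}, and \cite{KS,H1} for H\"older coefficients. Interpolation between a small error and a large smooth norm is used for densities in \cite{FP,BC}.

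Section 2 collects the analytic estimates. Section 3 contains the derivative estimate and the proof of Theorem \ref{t:main}, apart from conservativeness (Section 4) and existence (Appendix). Theorem \ref{t:sharp} is proved in Section 5.

We write $f\preceq g$ for $f\leq Cg$. Unless stated otherwise, constants depend only on $N$, $i_0$, $c_1$ and the exponents. In particular they never depend on the approximation parameter $n$. For $x\in\mT$, $|x|$ is the distance to $0$.

\section{Preliminaries}

In Sections 2--4 and the Appendix, the hypotheses of Theorem \ref{t:main} are in force. All the terms $\sL_ig_i$ are handled alike, so we write only one of them and drop the index. Choose $\theta\in(0,1)$ with $3/2+(1-\theta)\zeta/2>\alpha$, and set
$$
\gamma:=\beta\wedge(\theta\zeta),\qquad\nu:=\tfrac32+\tfrac\gamma5.
$$
Next choose $\kappa\in(\frac14,\frac12)$ and $\mu_0\in(0,\kappa)$ so close to $\frac12$ that, with $\mu_1:=(1-\theta)\kappa\zeta$,
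\begin{equation}\label{eq:par}
\nu+\mu_0>2,\qquad\nu+\mu_1>\alpha.
\end{equation}
If there are several terms, $\theta$ and $\kappa$ are chosen to suit all of them, and $\gamma$ is the minimum over them. For $\ell\in(0,1]$, put
$$
\varpi_\ell(x):=(1+|x|/\ell)^{-M},\qquad M:=\lceil10/\gamma\rceil.
$$

\subsection{Basic estimates}\label{s:basic}
Fix an even smooth $\chi:\mR\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-\frac32,\frac32]$. Let $S_n$ be the Fourier multiplier $\chi(\cdot/n)$, and let $S_\infty$ be the identity. Set
$$
\Delta_{-1}:=0,\quad\Delta_0:=S_1,\quad\Delta_j:=S_{2^j}-S_{2^{j-1}}\ (j\geq1),\quad\tilde\Delta_j:=\Delta_{j-1}+\Delta_j+\Delta_{j+1}.
$$
Then $\tilde\Delta_j\Delta_j=\Delta_j$. For non-integer $\mu>0$, the norm $\|f\|_\mu$ is equivalent to $\sup_j2^{j\mu}\|\Delta_jf\|_\infty$. For $\mu\in(0,1)$, define
$$
\|f\|_{\mu,1}:=\|f\|_{L^1}+\sup_{h\neq0}|h|^{-\mu}\|f(\cdot+h)-f\|_{L^1},
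$$
so that $\|\Delta_jf\|_{L^1}\preceq2^{-j\mu}\|f\|_{\mu,1}$. Writing $\langle\sL f,p\rangle=\sum_j\langle\sL\Delta_j\tilde\Delta_jf,\tilde\Delta_jp\rangle$, and likewise for $\p_x^2$, we get from \eqref{eq:par} that for every trigonometric polynomial $p$,
\begin{equation}\label{eq:pair}
|\langle\p_x^2f,p\rangle|\preceq\|f\|_{\mu_0,1}\|p\|_\nu,\qquad|\langle\sL f,p\rangle|\preceq\|f\|_{\mu_1,1}\|p\|_\nu.
\end{equation}

Let $\Phi_n,g_n,\sigma_n$ be the mollifications of $\Phi,g,\sigma$ in $y$ at scale $1/n$; for $n=\infty$ we do not mollify. They obey the same upper bounds and H\"older bounds. Let $\sA$ be the compact set of real matrices of norm at most $c_1$ whose eigenvalues have real part at least $1/(2c_1)$. We only consider $n$ so large that $\nabla\Phi_n\in\sA$ and $|\sigma_n^{-1}|\leq2c_1$. The arguments $(t,x)$ of the coefficients are often omitted.

The first lemma measures the effect of a localized bump on the coefficients.

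\begin{lemma}\label{l:bump}
Let $R\geq1$, $0<b\leq\ell^{1/2}\leq1$, $x_0\in\mT$, $y_0\in\mR^N$ and $A:=\nabla\Phi_n(y_0)$. Suppose that
$$
\|v\|_\kappa\leq R,\qquad|v(x_0)-y_0|\leq R\ell^\kappa,\qquad|\psi|+\ell|\psi'|\leq b\,\varpi_\ell(\cdot-x_0).
$$
Then $\|\psi\|_\kappa\preceq1$, and the functions
\begin{gather*}
E_0:=\Phi_n(v)+A\psi-\Phi_n(v+\psi),\qquad E_1:=g_n(v)-g_n(v+\psi),\\
E_2:=\sigma_n\sigma_n^*(v)-\sigma_n\sigma_n^*(v+\psi)
\end{gather*}
satisfy $\|E_0\|_{\mu_0,1}+\|E_1\|_{\mu_1,1}+\|E_2\|_{L^1}\preceq R\,\ell\,b^\gamma$.
\end{lemma}

\begin{proof}
We have $\|\psi\|_\kappa\preceq b\ell^{-\kappa}\leq1$ and $\|E_2\|_{L^1}\preceq\int|\psi|^\beta\preceq\ell b^\beta$.

Next, $|E_1|\preceq|\psi|^\zeta$ and $|E_1(x+h)-E_1(x)|\preceq R|h|^{\kappa\zeta}$. Taking a geometric mean gives
$$
|E_1(x+h)-E_1(x)|\preceq R|h|^{\mu_1}\big(|\psi(x)|^{\theta\zeta}+|\psi(x+h)|^{\theta\zeta}\big).
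$$
Integration in $x$ yields the bound on $E_1$.

Finally, $E_0=J(v,\psi)$ with $J(y,\eta):=\Phi_n(y)+A\eta-\Phi_n(y+\eta)$. Here
$$
J(y,0)=0,\qquad|\nabla_yJ|\preceq|\eta|^\beta,\qquad|\nabla_\eta J|\preceq(|y-y_0|+|\eta|)^\beta.
$$
Put $\lambda:=1+|x-x_0|/\ell$. Then $|v(x)-y_0|+b\preceq R\ell^\kappa\lambda$. Also $\ell^{\kappa\beta}b\leq\ell^\kappa b^\beta$, because $b\leq\ell^\kappa$. Hence $|E_0(x)|\preceq R\ell^\kappa b^\beta\lambda^{1-M}$ and $\|E_0\|_{L^1}\preceq R\ell^{1+\kappa}b^\beta$. This takes care of the increments with $|h|\geq\ell$. For $|h|<\ell$,
$$
|E_0(x+h)-E_0(x)|\preceq Rb^\beta\lambda^{-M\beta}|h|^\kappa+R\ell^{\kappa\beta}\lambda^{1-M}b|h|/\ell\preceq Rb^\beta\lambda^{-2}|h|^\kappa.
$$
Thus $\|E_0\|_{\kappa,1}\preceq R\ell b^\beta$, which suffices since $\mu_0<\kappa$.
\end{proof}

For a time interval $I$, let
$$
[f]_{\mu,I}:=\sup_{s,s'\in I,\ x,x'\in\mT}\frac{|f(s,x)-f(s',x')|}{(|x-x'|\vee|s-s'|^{1/2})^\mu}.
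$$

\begin{lemma}\label{l:conv}
Let $W,W'$ be independent white noises, let $\varsigma$ be a predictable field with $|\varsigma|\leq c_1$, and let $S,S'$ be Fourier multipliers with even symbols taking values in $[0,1]$. Let
$$
\dif Z=\p_x^2Z\,\dif s+S(\varsigma\,\dif W)+S'\dif W',\qquad Z(t)=0.
$$
For $\mu<\frac12$ and $m\geq1$, we have $\mE\big([Z]^m_{\mu,[t,T]}\,|\,\sF_t\big)\leq C_{\mu,m,T-t}$. Moreover,
\begin{equation}\label{eq:bad}
\mP\big([Z]_{\kappa,[t,t+\tau]}>1\,\big|\,\sF_t\big)\preceq\tau^4,\qquad\tau\in(0,1].
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is the usual consequence of Burkholder's inequality and Kolmogorov's criterion \cite[Chapter 3]{W}. The multipliers do no harm, since they do not increase the $L^2$-norms of increments of the heat kernel. Now take $\mu\in(\kappa,\frac12)$. As $Z(t)=0$, we have $[Z]_{\kappa,[t,t+\tau]}\leq2\tau^{(\mu-\kappa)/2}[Z]_{\mu,[t,t+1]}$. Chebyshev's inequality with large $m$ gives \eqref{eq:bad}.
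\end{proof}

If $Z$ starts at time $0$, the convolution restarted at time $t$ is
\begin{equation}\label{eq:restart}
Z^t(s):=Z(s)-\e^{(s-t)\p_x^2}Z(t),\qquad\text{and}\qquad[Z^t]_{\mu,[t,T]}\leq C_\mu[Z]_{\mu,[0,T]}.
\end{equation}

\subsection{Estimates of the frozen kernel}
For $A\in\sA$ and $n\leq\infty$, define
$$
L_A:=\p_x^2\big(\mathbb I+(A-\mathbb I)S_n\big),\qquad Q_\tau:=\e^{\tau L_A}.
$$

\begin{lemma}\label{l:ker}
Let $\tau\in[0,1]$ and $k=0,1,2$.
\begin{enumerate}[\rm (i)]
\item If $r=2^{-j}$ and $G$ is the kernel of $Q_\tau\Delta_j$ or of $Q_\tau\Delta_jS_n$, then
$|\p_x^kG|\preceq r^{-1-k}\e^{-c\tau/r^2}\varpi_r$.
\item If $n<\infty$, $\ell=n^{-1}\vee\sqrt\tau$ and $G$ is the kernel of $Q_\tau S_n$, then
$|\p_x^kG|\preceq\ell^{-1-k}\varpi_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The symbol of $Q_\tau$ is $\e^{-\tau\xi^2B(\xi)}$, where $B(\xi):=\mathbb I+\chi(\xi/n)(A-\mathbb I)\in\sA$. By compactness, $|\e^{-sB}|\preceq\e^{-cs}$ for $B\in\sA$ and $s\geq0$. Since $|B^{(i)}(\xi)|\leq C_i(n+|\xi|)^{-i}$ for $i\geq1$, we have
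$$
|\p_\xi^i(\tau\xi^2B(\xi))|\leq C_i(1+\tau\xi^2)\,d^i,\qquad d:=|\xi|^{-1}\wedge(\sqrt\tau+n^{-1}).
$$
Repeated use of $(\e^{P})'=\int_0^1\e^{(1-s)P}P'\e^{sP}\dif s$ gives, with a smaller $c$,
$$
\big|\p_\xi^i\e^{-\tau\xi^2B(\xi)}\big|\leq C_i\,d^i\,\e^{-c\tau\xi^2}.
$$
In case (i), the full symbol is supported in $|\xi|\leq2/r$, and its $i$th derivative is $O(r^i\e^{-c\tau/r^2})$. In case (ii), it is supported in $|\xi|\leq2n$, and its $i$th derivative is $O(\ell^i\e^{-c\tau\xi^2})$. Integrate by parts $M$ times in the Fourier integral on $\mR$, and then periodize.
\end{proof}

\subsection{H\"older estimates}
For $n\leq\infty$, define
$$
\sB_n(s,v):=\p_x^2v+S_n\Big(\p_x^2\big(\Phi_n(v)-v\big)+\sL g_n(s,\cdot,v)\Big).
$$
Thus $\sB_\infty$ is the drift of \eqref{eq:main}. The next lemma is deterministic.

\begin{lemma}\label{l:hol}
There are $\eps_0\in(0,1)$ and $K\geq1$ with the following property. Let $n\leq\infty$, $R\geq1$ and $I=[t,t+\tau]$ with $\tau\leq1$. Let $v,Z$ be H\"older continuous of some order on $I\times\mT$, and suppose that
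$$
\p_s(v-Z)=\sB_n(s,v)-\p_x^2Z,\qquad Z(t)=0,\qquad\|v(t)\|_\kappa\leq R,\qquad[Z]_{\kappa,I}\leq R.
$$
Then $[v]_{\kappa,I}<\infty$. Moreover, $[v]_{\kappa,I}\leq KR$, and hence $\sup_I\|v\|_\kappa\leq3KR$, in each of the following cases:
\begin{enumerate}[\rm (a)]
\item $\sup_{s\in I}\|v(s)-v(t)\|_\infty\leq\eps_0$;
\item $\tau\leq t_R:=\big(\eps_0/(2KR)\big)^{2/\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the modulus of continuity of $v$ on $I\times\mT$ for the distance $|x-x'|\vee|s-s'|^{1/2}$. Then $\omega(\lambda r)\preceq\lambda^2\omega(r)$ for $\lambda\geq1$. Fix $(s_0,x_0)\in I\times\mT$, and put
$$
y_0:=v(s_0,x_0),\qquad A:=\nabla\Phi_n(y_0),\qquad\rho:=\Phi_n(v)-\Phi_n(y_0)-A(v-y_0).
$$
The function $w:=v-Z$ solves
\begin{equation}\label{eq:frozen}
\p_sw=L_Aw+S_n\Big(\p_x^2\rho+(A-\mathbb I)\p_x^2Z+\sL g_n(v)\Big).
\end{equation}
Let $r=2^{-j}$ and $\lambda:=1+(|x-x_0|+|s-s_0|^{1/2})/r$. We have
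\begin{gather*}
|\rho(s,x)|\preceq\lambda^4\omega(r)(1\wedge\omega(r))^\beta,\qquad\|\tilde\Delta_jv(t)\|_\infty+\|\tilde\Delta_jZ\|_\infty\preceq Rr^\kappa,\\
\|\Delta_j\sL g_n(v)\|_\infty\preceq r^{-\alpha}\big(r^{1/2}+\omega(r)\big)^\zeta.
\end{gather*}
Apply $\Delta_j$ to \eqref{eq:frozen} and evaluate the variation of constants formula at $(s_0,x_0)$. Lemma \ref{l:ker}(i) gives $|\Delta_jw(s_0,x_0)|\preceq D(r)$, where
$$
D(r):=Rr^\kappa+\omega(r)(1\wedge\omega(r))^\beta+r^{2-\alpha}\big(r^{1/2}+\omega(r)\big)^\zeta.
$$
The point $(s_0,x_0)$ was arbitrary. Bernstein's inequality and a second use of \eqref{eq:frozen} therefore give
$$
\|\Delta_jw\|_\infty+r\|\p_x\Delta_jw\|_\infty+r^2\|\p_s\Delta_jw\|_\infty\preceq D(r).
$$
Summing over $j$, we obtain
\begin{equation}\label{eq:omega}
\omega(r)\preceq Rr^\kappa+\sum_{j\geq0}(1\wedge2^jr)\,D(2^{-j}),\qquad r\in(0,1].
\end{equation}

By \eqref{eq:sub}, $2-\alpha\geq(1-\zeta)/2$. So if $\omega(r)=O(r^\mu)$ with $0<\mu<\kappa$, then \eqref{eq:omega} improves $\mu$ to
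$$\min\big\{\kappa,\ (1+\beta)\mu,\ \mu+(1-\zeta)(\tfrac12-\mu)\big\}.$$
After finitely many steps we reach $\kappa$. Hence $H:=\sup_{r\leq1}r^{-\kappa}\omega(r)$ is finite.

In case (a), $\omega(r)\leq2\eps_0+Rr^\kappa$. Thus for each $r$, either $\omega(r)\leq4\eps_0$ or $\omega(r)\leq2Rr^\kappa$. Applying Young's inequality to the last term of $D$, we get
$$
D(r)\leq C_{\eps_0}Rr^\kappa+2(4\eps_0)^\beta\omega(r).
$$
By \eqref{eq:omega}, $H\leq C'_{\eps_0}R+C\eps_0^\beta H$. Choosing $\eps_0$ small proves the claim in case (a).

In case (b), suppose that $\|v(s)-v(t)\|_\infty$ first reaches $\eps_0$ at some $s_1\in I$. Case (a) on $[t,s_1]$ gives $\eps_0\leq KRt_R^{\kappa/2}=\eps_0/2$, which is absurd. So (b) implies (a).
\end{proof}

\begin{corollary}\label{c:sol}
Let $u$ be a solution with $u_0\in C^\kappa$. Almost surely, $\|u(s)\|_\kappa$ is locally bounded on $[0,\fe)$, and it is unbounded as $s\uparrow\fe$ if $\fe<\infty$. For $R\geq1$ and $\tau\leq t_R$,
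\begin{equation}\label{eq:expl}
\mP(\fe\leq t+\tau\,|\,\sF_t)\preceq\tau^4\quad\text{on }\{t<\fe,\ \|u(t)\|_\kappa\leq R\}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\dif Z=\p_x^2Z\dif s+\sigma(u)\dif W$ with $Z(0)=0$, and apply Lemma \ref{l:hol} with $n=\infty$ to $u$ and $Z^t$. Its first assertion gives local boundedness. If $\|u\|_\kappa$ stayed bounded up to $\fe<\infty$, then case (b) and \eqref{eq:restart} would make $u$ uniformly H\"older continuous near $\fe$, contradicting (S3). For the same reason, $\fe>t+\tau$ when $\|u(t)\|_\kappa\leq R$ and $[Z^t]_{\kappa,[t,t+\tau]}\leq1$. Now use \eqref{eq:bad}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\subsection{Duhamel's formula}
Let $n<\infty$. Let $\mH_n$ be the space of $\mR^N$-valued trigonometric polynomials of degree at most $2n$, let $\Pi_n$ be the orthogonal projection onto it, and put $S_n':=\Pi_n-S_n$. With a second, independent white noise $W'$, consider the diffusion in $\mH_n$ given by
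\begin{equation}\label{eq:ref}
\dif V=\sB_n(s,V)\,\dif s+S_n\big(\sigma_n(V)\,\dif W\big)+S_n'\,\dif W'.
\end{equation}
If $V(t)=v$ and $\|v\|_\kappa\leq R$ with $R\geq1$, then Lemmas \ref{l:conv} and \ref{l:hol} give
\begin{equation}\label{eq:good}
\mP\big([V]_{\kappa,[t,t+\tau]}>KR\big)\preceq\tau^4,\qquad\tau\leq t_R.
\end{equation}

Let $\sC$ be the class of functions $F$ on $C(\mT;\mR^N)$ that satisfy $|F|\leq1$ and are $C_c^\infty$ functions of finitely many real Fourier coefficients. The total variation norm of a signed measure is the supremum of its integrals over a fixed countable subclass of $\sC$. Fix $F\in\sC$ and $T>0$, and set
$$
U(t,v)=U_n(t,v):=\mE\big(F(V(T))\,\big|\,V(t)=v\big),\qquad t\leq T,\ v\in\mH_n.
$$
The coefficients of \eqref{eq:ref} are continuous in time and have bounded derivatives in $v$ of every positive order. So $U$ is of class $C^{1,2}$, has bounded derivatives in $v$, and solves the backward Kolmogorov equation (see \cite[Chapter 9]{DZ}). These bounds depend on $n$. By \eqref{eq:good}, we also have, uniformly in $n$,
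\begin{equation}\label{eq:end}
|U(T-\delta,v)-F(v)|\leq C_F(1+\|v\|_\kappa)\,\delta^{\kappa/2}.
\end{equation}
(For $\delta>t_R$ with $R=1+\|v\|_\kappa$, this follows from $|F|\leq1$.)

Define a vector $p(x)$ and a symmetric matrix $\Gamma(x)$, both depending on $(t,v)$, by
$$
\xi\cdot p(x):=DU(t,v)[\xi S_n\delta_x],\qquad\xi\cdot\Gamma(x)\xi:=D^2U(t,v)[\xi S_n\delta_x,\xi S_n\delta_x],\qquad\xi\in\mR^N.
$$
Put $\Lambda(t,v):=\|p\|_\nu+\|\Gamma\|_\infty$ and, with $\sup\emptyset=0$,
$$
\fm(R):=\sup\big\{\Lambda(t,v):0\leq t\leq T-R^{-1},\ v\in\mH_n,\ \|v\|_\kappa\leq R\big\},\qquad R\geq1.
$$
For fixed $n$, $F$ and $T$, the function $\fm$ is bounded.

\begin{lemma}[Duhamel's formula]\label{l:duh}
Let $X$ be an $\mH_n$-valued It\^o process with
$$
\dif X=\Big(\sB_n(s,X)+S_n(\p_x^2E_0+\sL E_1)\Big)\dif s+S_n(\varsigma\,\dif W)+S_n'\dif W',
$$
where $\varsigma$ is bounded. Put $E_2:=\varsigma\varsigma^*-\sigma_n\sigma_n^*(X)$. Then $U(s,X(s))-\int^s\sR(s')\dif s'$ is a martingale, where
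$$
|\sR(s)|\preceq\Lambda(s,X(s))\big(\|E_0\|_{\mu_0,1}+\|E_1\|_{\mu_1,1}+\|E_2\|_{L^1}\big).
$$
\end{lemma}

\begin{proof}
It\^o's formula and the backward equation give
$$
\sR=\langle\p_x^2E_0+\sL E_1,p\rangle+\frac12\int_\mT{\rm tr}\big(E_2(x)\Gamma(x)\big)\dif x,
$$
with $p$ and $\Gamma$ taken at $(s,X(s))$. Now apply \eqref{eq:pair}.
\end{proof}

\subsection{Gradient and fractional derivative estimates}
Fix $R\geq1$, $t\leq T-R^{-1}$, $x_0\in\mT$, and $v,e\in\mH_n$ with $\|v\|_\kappa\leq R$. Freeze the coefficient at $A:=\nabla\Phi_n(v(x_0))$. For $0<\tau\leq t_R/2$, define
$$
e_s:=Q_se,\qquad f_\tau(t+s):=\tau^{-1}1_{[\tau,2\tau]}(s)\,e_s.
$$
For $z\in\mR$, let $V^{\tau,z}$ start from $v$ at time $t$ and solve \eqref{eq:ref} with the extra drift $zf_\tau$. Set
$$
\varphi_\tau(z):=\mE F\big(V^{\tau,z}(T)\big).
$$
Since $t_R\leq1/(2R)$, the force is switched off before time $T$. We first note that
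\begin{equation}\label{eq:lim}
\lim_{\tau\to0}\varphi_\tau'(0)=DU(t,v)[e],\qquad\lim_{\tau\to0}\varphi_\tau''(0)=D^2U(t,v)[e,e].
\end{equation}
Indeed, $n$ is fixed here, and $V^{\tau,z}(t+2\tau)\to v+ze$ in probability. So $\varphi_\tau(z)\to U(t,v+ze)$ by the Markov property. As $\int\|f_\tau(s)\|_\infty\dif s$ is bounded in $\tau$, so are the moments of the $z$-derivatives of $V^{\tau,z}$. Thus the first three derivatives of $\varphi_\tau$ are bounded uniformly in $\tau$, and \eqref{eq:lim} follows from the Arzel\`a--Ascoli theorem.

The next lemma is the heart of the paper.

\begin{lemma}\label{l:key}
There is a $K_1\geq2$ such that the following holds. Let $4\tau\leq t_R$, $\sqrt\tau\leq\ell\leq1$ and $a>0$, and suppose that
\begin{equation}\label{eq:prof}
|e_s|+\ell|\p_xe_s|\leq a\,\varpi_\ell(\cdot-x_0),\qquad s\in[\tau,4\tau].
\end{equation}
Put $z_0:=a^{-1}\sqrt{\tau/\ell}$. Then for $k=1,2$,
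\begin{align}
|\varphi_\tau^{(k)}(0)|&\preceq z_0^{-k},\label{eq:k1}\\
|\varphi_\tau^{(k)}(0)-\varphi_{2\tau}^{(k)}(0)|&\preceq z_0^{-k}\,\ell\,\tau^{1+\gamma/5}\big(1+R\,\fm(K_1R)\big).\label{eq:k2}
\end{align}
\end{lemma}

\begin{proof}
Throughout, $\tau'\in\{\tau,2\tau\}$, and $V$ is the unforced solution with $V(t)=v$.

\medskip\noindent(1) \emph{Smoothness in $z$.} Let $\mathcal M$ be the martingale
$$
\mathcal M:=\int_t^\cdot\big\langle\sigma_n(V)^{-1}f_{\tau'},\dif W\big\rangle+\int_t^\cdot\langle f_{\tau'},\dif W'\rangle,
$$
and let $\mathcal E(z):=\exp\big(z\mathcal M_T-\frac12z^2\langle\mathcal M\rangle_T\big)$. By \eqref{eq:prof},
$$\langle\mathcal M\rangle_T\preceq a^2\ell/\tau=z_0^{-2}.$$
Since $f_{\tau'}$ takes values in $\mH_n$, we have $S_nf_{\tau'}+S_n'f_{\tau'}=f_{\tau'}$. By Girsanov's theorem, the law of $V^{\tau',z}$ is therefore the law of $V$ under $\mathcal E(z)\mP$. In particular, $\varphi_{\tau'}(z)=\mE[F(V(T))\mathcal E(z)]$ extends to an entire function. For complex $z$ with $|z|\leq2z_0$, we have $\mE|\mathcal E(z)|^2\preceq1$. Cauchy's estimate gives
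\begin{equation}\label{eq:cauchy}
|\varphi_{\tau'}^{(m)}(z)|\leq C_mz_0^{-m},\qquad|z|\leq z_0,\ m\geq0.
\end{equation}
This contains \eqref{eq:k1}.

\medskip\noindent(2) \emph{Comparison of two scales.} Let $z\in[-z_0,z_0]$, and write $\bar V:=V^{\tau',z}$. Let $\varrho$ be the first time $s\geq t$ at which
$$
\|\bar V(s)\|_\kappa\geq4KR\qquad\text{or}\qquad\|\bar V(s)-v\|_\infty\geq3KR\tau^{\kappa/2}.
$$
By \eqref{eq:good}, step (1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:rho}
\mP(\varrho\leq t+4\tau)\preceq\tau^2.
\end{equation}
For $s\in[\tau,4\tau]$, define the part of the bump that has not yet been delivered:
$$
\psi(t+s):=z\,\big(1\wedge(2-s/\tau')^+\big)\,e_s.
$$
Then $\p_s\psi=L_A\psi-zf_{\tau'}$. Consequently the force cancels in the equation for $X:=\bar V+\psi$. On $[t+\tau,t+4\tau]$, this process has the form required in Lemma \ref{l:duh}, with
$$
E_0=\Phi_n(\bar V)+A\psi-\Phi_n(\bar V+\psi),\quad E_1=g_n(\bar V)-g_n(\bar V+\psi),\quad\varsigma=\sigma_n(\bar V).
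$$
For both values of $\tau'$, its end points are
$$
X(t+\tau)=V(t+\tau)+ze_\tau,\qquad X(t+4\tau)=\bar V(t+4\tau).
$$
Put $b:=\sqrt{\tau/\ell}$, so that $b\leq\tau^{1/4}\leq\ell^{1/2}$. By \eqref{eq:prof}, $|\psi|+\ell|\p_x\psi|\leq b\varpi_\ell(\cdot-x_0)$. Before time $\varrho$, Lemma \ref{l:bump} thus applies to $\bar V$ and $\psi$, with $y_0=v(x_0)$ and with $4KR$ in place of $R$. At these times we also have $\|X\|_\kappa\leq K_1R$ for a suitable $K_1\geq2$, and $t+4\tau\leq T-(K_1R)^{-1}$. Hence
$$|\sR|\preceq R\,\ell\,\tau^{\gamma/4}\fm(K_1R)\quad\text{before }\varrho.$$
Stop the martingale of Lemma \ref{l:duh} at $(\varrho\vee(t+\tau))\wedge(t+4\tau)$, and use $|U|\leq1$ and \eqref{eq:rho}. Since $\varphi_{\tau'}(z)=\mE U(t+4\tau,X(t+4\tau))$, we get
$$
\big|\varphi_{\tau'}(z)-\mE U\big(t+\tau,V(t+\tau)+ze_\tau\big)\big|\preceq R\,\ell\,\tau^{1+\gamma/4}\fm(K_1R)+\tau^2.
$$
The expectation on the left does not depend on $\tau'$. So the function $\phi(y):=\varphi_\tau(z_0y)-\varphi_{2\tau}(z_0y)$ satisfies
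\begin{equation}\label{eq:small}
\sup_{[-1,1]}|\phi|\preceq R\,\ell\,\tau^{1+\gamma/4}\fm(K_1R)+\tau^2.
\end{equation}

\medskip\noindent(3) \emph{Interpolation.} Let $m\geq3$ and $h\in(0,1]$. Compare $\phi$ on $[-h,h]$ with its Taylor polynomial of degree $m-1$. Since all norms on polynomials of this degree are equivalent,
$$
|\phi^{(k)}(0)|\leq C_mh^{-2}\Big(\sup_{[-1,1]}|\phi|+h^m\sup_{[-1,1]}|\phi^{(m)}|\Big),\qquad k=1,2.
$$
Take $h=\tau^{\gamma/40}$ and $m=\lceil80/\gamma\rceil$. By \eqref{eq:cauchy} and \eqref{eq:small},
$$
|\phi^{(k)}(0)|\preceq R\,\ell\,\tau^{1+\gamma/5}\fm(K_1R)+\tau^{2-\gamma/20}.
$$
As $\ell\geq\sqrt\tau$, the last term is at most $\ell\tau^{1+\gamma/5}$. This proves \eqref{eq:k2}.
\end{proof}

\begin{theorem}\label{t:der}
Let $q:=20/\gamma$. There is a constant $C$, independent of $n$, $T$ and $F\in\sC$, such that $\fm(R)\leq CR^q$ for all $R\geq1$.
\end{theorem}

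\begin{proof}
Keep the notation above. Let $0<\tau_0\leq t_R/4$, $\tau_i:=2^{-i}\tau_0$ and $B:=1+R\fm(K_1R)$. By \eqref{eq:lim}, for $k=1,2$ the $k$th derivative of $U(t,\cdot)$ at $v$ in the direction $e$ equals
\begin{equation}\label{eq:tel}
\varphi_{\tau_0}^{(k)}(0)+\sum_{i\geq1}\Big(\varphi_{\tau_i}^{(k)}(0)-\varphi_{2\tau_i}^{(k)}(0)\Big).
\end{equation}
Let $\xi\in\mR^N$ be a unit vector.

\medskip\noindent(1) Take $k=2$ and $e=\xi S_n\delta_{x_0}$. By Lemma \ref{l:ker}(ii), \eqref{eq:prof} holds with $\ell=n^{-1}\vee\sqrt\tau$ and $a=C/\ell$. Thus $z_0^{-2}\preceq(\ell\tau)^{-1}$. Lemma \ref{l:key} and \eqref{eq:tel} give
$$
|\xi\cdot\Gamma(x_0)\xi|\preceq\tau_0^{-3/2}+B\sum_{i\geq1}\tau_i^{\gamma/5}\preceq\tau_0^{-2}+B\tau_0^{\gamma/10}.
$$

\medskip\noindent(2) Take $k=1$ and $e=\xi\Delta_jS_n\delta_{x_0}$, and put $r=2^{-j}$. Then $DU(t,v)[e]=\xi\cdot\Delta_jp(x_0)$. By Lemma \ref{l:ker}(i), \eqref{eq:prof} holds with $\ell=r\vee\sqrt\tau$ and $a=C\ell^{-1}(r/\ell)^2$. Thus
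$$
z_0^{-1}\preceq(r/\ell)^2(\ell\tau)^{-1/2}\leq r^\nu\tau^{-2}.
$$
Since $\tau\leq\ell^2$, $r\leq\ell$ and $\nu=\frac32+\frac\gamma5<2$, we also have
$$
z_0^{-1}\ell\,\tau^{1+\gamma/5}\preceq(r/\ell)^2\ell^{1/2}\tau^{1/2+\gamma/5}\leq(r/\ell)^2\ell^\nu\tau^{\gamma/10}\leq r^\nu\tau^{\gamma/10}.
$$
Hence $|\Delta_jp(x_0)|\preceq r^\nu\big(\tau_0^{-2}+B\tau_0^{\gamma/10}\big)$.

\medskip\noindent(3) Taking suprema over $x_0,\xi,j,t$ and $v$, we arrive at
$$
\fm(R)\leq C\tau_0^{-2}+C\tau_0^{\gamma/10}R\,\fm(K_1R).
$$
Choose $\tau_0=\delta R^{-10/\gamma}$. Since $10/\gamma>2/\kappa$, this is admissible for all $R\geq1$ once $\delta$ is small. The number $\bar\fm:=\sup_{R\geq1}R^{-q}\fm(R)$ is finite and satisfies
$$
\bar\fm\leq C\delta^{-2}+C\delta^{\gamma/10}K_1^q\,\bar\fm.
$$
For sufficiently small $\delta$, the last term is absorbed.
\end{proof}

\subsection{Uniqueness}
We now compare an arbitrary solution with the diffusions \eqref{eq:ref}.

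\begin{lemma}\label{l:cmp}
Let $u$ be a solution with $u_0\in C^\kappa$, and let $t<T$. Almost surely on $\{t<\fe\}$,
$$
\limsup_{n\to\infty}\Big|U_n\big(t,S_nu(t)\big)-\mE\big(F(u(T))\,\big|\,\sF_t\big)\Big|\leq2\,\mP(\fe\leq T\,|\,\sF_t).
$$
\end{lemma}

\begin{proof}
Let $R\geq1$. We work on $\{t<\fe,\ \|u(t)\|_\kappa\leq R\}$, and let $\varrho$ be the first time after $t$ at which $\|u\|_\kappa>R$. By Corollary \ref{c:sol}, $\varrho\wedge T<\fe$. Enlarge the space by an independent white noise $W'$, and set
$$
\dif Y=\p_x^2Y\dif s+S_n'\dif W',\quad Y(t)=0,\qquad X:=S_nu+Y.
$$
By Lemma \ref{l:conv}, the conditional moments of $D:=R+\sup_{[t,T]}\|Y\|_\kappa$ are bounded in $n$. Up to time $\varrho$, the process $X$ has the form required in Lemma \ref{l:duh}, with
$$
E_0=\big(\Phi(u)-u\big)-\big(\Phi_n(X)-X\big),\qquad E_1=g(u)-g_n(X),\qquad\varsigma=\sigma(u).
$$
We have $\|X\|_\kappa\preceq D$. Since $Y$ has no frequencies below $n$, we also have $\|X-u\|_\infty\preceq Dn^{-\kappa}$. Therefore
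$$
\|E_0\|_\infty+\|E_1\|_\infty+\|E_2\|_\infty\preceq Dn^{-\kappa\gamma},\qquad\|E_0\|_\kappa+\|E_1\|_{\kappa\zeta}\preceq D.
$$
Recall that $\mu_0<\kappa$ and $\mu_1<\kappa\zeta$. Interpolation and Theorem \ref{t:der} give, for some $c>0$ and every small $\delta>0$,
$$
|\sR(s)|\preceq(D+\delta^{-1})^qDn^{-c},\qquad t\leq s<\varrho':=\varrho\wedge(T-\delta).
$$
It follows that
$$
\big|U_n(t,S_nu(t))-\mE\big(U_n(\varrho',X(\varrho'))\,\big|\,\sF_t\big)\big|\leq C_{R,\delta,T}\,n^{-c}.
$$
For large $n$ we have $F(X)=F(u)$. Use \eqref{eq:end} on $\{\varrho>T\}$, and $|U_n|,|F|\leq1$ on its complement. The $\limsup$ in the statement is then at most
$$
2\mP(\varrho\leq T|\sF_t)+C_{F,R,T}\,\delta^{\kappa/2}+\mE\big(|F(u(T-\delta))-F(u(T))|1_{\varrho>T}\,\big|\,\sF_t\big).
$$
Let $\delta\to0$ and then $R\to\infty$, using Corollary \ref{c:sol} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
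Assertion (1) is Proposition \ref{p:ex}, and assertion (3) is Proposition \ref{p:cons}.

\medskip\noindent(2) Let $u,u'$ be two solutions starting from $u_0$. Fix a dyadic $T_0>0$ and $R\geq1\vee\|u_0\|_\kappa$. Let $\tau=2^{-i}\leq t_R$ be so small that $T_0/\tau\in\mN$. Let $\lambda_l$ be the law of $\mathbf u_l:=(u(0),u(\tau),\dots,u(l\tau))$ restricted to the event
$$
\Omega_l:=\Big\{l\tau<\fe,\ \max_{k\leq l}\|u(k\tau)\|_\kappa\leq R\Big\}.
$$
Let $\pi_l(\mathbf v,\cdot)$ be the conditional law of $u((l+1)\tau)$ given $\mathbf u_l=\mathbf v=(v_0,\dots,v_l)$, restricted to $C(\mT;\mR^N)$. Define $\lambda_l'$ and $\pi_l'$ from $u'$ in the same way.

Apply Lemma \ref{l:cmp} with $t=l\tau$ and $T=(l+1)\tau$, together with \eqref{eq:expl}. For each $F\in\sC$, we get
$$
\Big|\pi_l(\mathbf v,F)-\limsup_{n\to\infty}U_n(l\tau,S_nv_l)\Big|\preceq\tau^4\qquad\text{for $\lambda_l$-a.e. }\mathbf v.
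$$
The same holds for $u'$, with the same functions $U_n$, and the constant does not depend on $F$. Taking the supremum over countably many $F$, we find that
$$\|\pi_l(\mathbf v,\cdot)-\pi_l'(\mathbf v,\cdot)\|_{\rm TV}\preceq\tau^4\qquad\text{for $(\lambda_l\wedge\lambda_l')$-a.e. }\mathbf v.$$
Now $\lambda_{l+1}$ is the restriction of $\lambda_l\otimes\pi_l$ to $\{\|v_{l+1}\|_\kappa\leq R\}$, and likewise for $\lambda'_{l+1}$. Hence
$$
\|\lambda_{l+1}-\lambda_{l+1}'\|_{\rm TV}\leq\|\lambda_l-\lambda_l'\|_{\rm TV}+C\tau^4.
$$
Since $\lambda_0=\lambda_0'$, this gives $\|\lambda_{T_0/\tau}-\lambda_{T_0/\tau}'\|_{\rm TV}\leq CT_0\tau^3$.

As $i\to\infty$, the events $\Omega_{T_0/\tau}$ decrease to $\{T_0<\fe,\ \sup_{[0,T_0]}\|u\|_\kappa\leq R\}$, by lower semicontinuity of $\|\cdot\|_\kappa$. As $R\to\infty$, the latter events increase to $\{T_0<\fe\}$. So the joint laws at dyadic times in $[0,T_0]$, restricted to survival beyond $T_0$, are the same for $u$ and $u'$. As $T_0$ varies, they determine the law of $(u,\fe)$.

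\medskip\noindent(4) The hypotheses are invariant under time shifts. By (1)--(3), we may define $P_{t,T}F(v)$ as the expectation of $F(u(T))$ for the solution started from $v\in C^\kappa$ at time $t$. Since $\fe=\infty$, Lemma \ref{l:cmp} shows that for $F\in\sC$,
$$
P_{t,T}F(v)=\lim_{n\to\infty}U_n(t,S_nv),\qquad\mE\big(F(u(T))\,|\,\sF_t\big)=P_{t,T}F(u(t)).
$$
This is the Markov property. Furthermore, $DU_n[S_n(v-v')]=\langle p,v-v'\rangle$. Integrating along the segment from $S_nv'$ to $S_nv$ and using Theorem \ref{t:der}, we obtain \eqref{eq:grad} for $F\in\sC$. This bounds the total variation distance of the two laws, so \eqref{eq:grad} holds for all bounded Borel $F$.
\end{proof}

\section{Proof of conservativeness}

In the scalar case we compare $u$ with the deterministic equation on short time intervals, an idea that also underlies \cite{OW1}. We use the following form of the De Giorgi--Nash theorem (see \cite[Chapters III and V]{LSU}). Let $N=1$. For every $w_0\in C(\mT)$, the equation $\p_s\bar w=\p_x^2\Phi(\bar w)$ has a continuous weak solution with $\bar w(0)=w_0$. Moreover, for some $\mu_*=\mu_*(c_1)>0$,
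\begin{equation}\label{eq:dgn}
\|\bar w(\tau)\|_{\mu_*}\preceq\big(\tau^{-\mu_*/2}\|w_0\|_\infty\big)\wedge\|w_0\|_{1/4},\qquad\tau\in(0,1].
\end{equation}

\begin{proposition}\label{p:cons}
Suppose that $N=1$ or that $\Phi$ is affine. Let $u_0\in C^\kappa$, and let $u$ be an adapted continuous field satisfying {\rm (S1)} and {\rm (S3)}. Then {\rm (S2)} holds and $\fe=\infty$ almost surely.
\end{proposition}

\begin{proof}
It suffices to show that $u$ is uniformly H\"older continuous on $[0,T\wedge\fe)\times\mT$ for each $T$. Fix $0<\mu<\frac14\wedge(2-\alpha)$. Let
$$
\dif Z=\big(\p_x^2Z+\sL g(u)\big)\dif s+\sigma(u)\dif W,\qquad Z(0)=0.
$$
Since $g$ is bounded, the $j$th block of the drift part of $Z$ is $O(2^{-j(2-\alpha)})$, and its time derivative is $O(2^{j\alpha})$. Together with Lemma \ref{l:conv}, this gives $[Z]_{\mu,[0,T]}<\infty$ almost surely. If $\Phi$ is affine, the same argument with $\nabla\Phi\,\p_x^2$ in place of $\p_x^2$ applies to $u$ itself, and we are done.

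Let $N=1$. We argue pathwise, and constants may now depend on $T$, $u_0$, $\Phi(0)$ and $[Z]_{\mu,[0,T]}$. Let $0\leq t<s<T\wedge\fe$ with $\tau:=s-t\leq1$. With $Z^t$ as in \eqref{eq:restart}, the function $w:=u-Z^t$ solves
$$
\p_sw=\p_x^2\big(\Phi(w)+f\big),\qquad f:=\Phi(w+Z^t)-\Phi(w)-Z^t.
$$
On $[t,s]$ we have $|f|+|Z^t|\preceq\tau^{\mu/2}$. Let $\bar w$ be the solution of the deterministic equation with $\bar w(t)=u(t)$, and put
$$
H:=\int_t^\cdot\big(\Phi(w)-\Phi(\bar w)+f\big)\dif s'.
$$
Then $\p_x^2H=w-\bar w$, so $H$ is of class $C^{1,2}$. At a spatial maximum of $H$ we have $w\leq\bar w$, and hence $\p_sH\leq f$ because $\Phi$ is increasing. The reverse inequalities hold at a minimum. Therefore $\|H(s)\|_\infty\preceq\tau^{1+\mu/2}$.

Write $u=Z^t+\p_x^2H+\bar w$. For $r=2^{-j}$, we obtain
$$
\|\Delta_ju(s)\|_\infty\preceq\tau^{\mu/2}+r^{-2}\tau^{1+\mu/2}+r^{\mu_*}\|\bar w(s)\|_{\mu_*}.
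$$
Choose $\tau=s\wedge r^{2-\mu/2}$, and note that $(2-\mu/2)(1+\mu/2)>2$. Use the first bound in \eqref{eq:dgn} if $\tau<s$, and the second if $\tau=s$. With $u^*(s):=\sup_{[0,s]}\|u\|_\infty$, this gives, for some $c>0$,
\begin{equation}\label{eq:high}
\|\Delta_ju(s)\|_\infty\preceq2^{-cj}\big(1+u^*(s)\big).
\end{equation}
The equation itself gives
\begin{equation}\label{eq:low}
\|\p_s\Delta_j(u-Z)(s)\|_\infty\preceq4^j\big(1+u^*(s)\big).
\end{equation}
Use \eqref{eq:high} for $j>j_0$ and \eqref{eq:low} for $j\leq j_0$, with $j_0$ large. Then
$$u^*(s)\leq\tfrac12u^*(s)+C+C\int_0^su^*(s')\dif s'.$$
By Gronwall's lemma, $u^*$ is bounded on $[0,T\wedge\fe)$. Now \eqref{eq:high} and \eqref{eq:low} yield uniform H\"older continuity in $x$ and in time.
\end{proof}

\section{Proof of Theorem \ref{t:sharp}}

Let $Z$ solve $\dif Z=\p_x^2Z\dif t+\dif W$ with $Z(0)=0$. Fix a smooth non-decreasing $\vartheta$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Both examples are of Peano type: the drift produces a signal which, at small scales, is larger than the noise.

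\subsection{Pointwise drifts}
Put $\mu:=\zeta/2+2-\alpha$. By assumption, $\mu<\frac12$. Take a smooth $\eta\geq0$ supported in $[-1,1]$ with $\eta(0)>0$. For $\delta,t\in(0,1]$, define
$$
f(t,x):=t^{\zeta/4}\eta\Big(\frac x{\delta\sqrt t}\Big),\qquad\Theta(t):=\int_0^t(-\Delta)^{\alpha/2}\e^{(t-s)\p_x^2}f(s)\,\dif s.
$$

\begin{lemma}\label{l:pos}
There are $\delta,c,t_0\in(0,1)$ such that $\Theta(t,x)\geq3ct^{\mu/2}$ for $t\leq t_0$ and $|x|\leq\delta\sqrt t$.
\end{lemma}

\begin{proof}
Let $k_\tau$ be the kernel of $(-\Delta)^{\alpha/2}\e^{\tau\p_x^2}$ on $\mR$. It satisfies $|k_\tau(x)|\preceq(\sqrt\tau+|x|)^{-1-\alpha}$, the one-dimensional form of the fractional derivative estimate for Gaussian kernels in \cite[Section 2.2]{CHXZ}. Let $\Theta_\mR$ be defined like $\Theta$, but on $\mR$. Periodization changes $k_\tau$ on $[-2,2]$ by a uniformly bounded function. So for $|x|\leq1$,
$$\Theta(t,x)-\Theta_\mR(t,x)=O(t)=o(t^{\mu/2}).$$
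By scaling, $\Theta_\mR(t,x)=t^{\mu/2}\Theta_\mR(1,x/\sqrt t)$, and
$$
\delta^{\alpha-2}\Theta_\mR(1,\delta x)=\int_0^{\delta^{-2}}(1-\delta^2\tau)^{\zeta/4}\Big(k_\tau*\eta\big(\cdot/\sqrt{1-\delta^2\tau}\,\big)\Big)(x)\,\dif\tau.
$$
For $\delta\leq\frac12$, the integrand is $O(1\wedge\tau^{-(1+\alpha)/2})$, which is integrable. As $\delta\to0$, the right-hand side therefore converges, uniformly for $|x|\leq1$, to
$$
\int_0^\infty k_\tau*\eta(x)\,\dif\tau=(-\Delta)^{\alpha/2-1}\eta(x)=c_\alpha\int_\mR|x-y|^{1-\alpha}\eta(y)\,\dif y>0.
$$
Fix $\delta$ small, and then choose $c$ and $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}(i)]
Set $g(0,\cdot,\cdot):=0$ and
$$
g(t,x,y):=f(t,x)\,\vartheta\big(y/(ct^{\mu/2})\big),\qquad t\in(0,1].
$$
For $t>1$, set $g(t,\cdot,\cdot):=g(1,\cdot,\cdot)$. For $t\leq1$ we have
$$|g|\preceq t^{\zeta/4},\qquad|\p_xg|\preceq t^{\zeta/4-1/2},\qquad|\p_yg|\preceq t^{\zeta/4-1/4}.$$
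So $g$ is continuous and satisfies {\bf (H$^g$)} with exponent $\zeta$.

Since $\mu<\frac12$, Lemma \ref{l:conv} shows that $\|Z(t)\|_\infty=o(t^{\mu/2})$ almost surely. Hence
$$
\varrho:=t_0\wedge\inf\{t>0:\|Z(t)\|_\infty>ct^{\mu/2}\}
$$
is an almost surely positive stopping time. On $[0,\varrho]$ we have $g(Z)=0$ and, by Lemma \ref{l:pos}, $g(Z+\Theta)=f$. Thus $Z$ and $Z+\Theta$ both solve the equation up to time $\varrho$.

After time $\varrho$, the function $g$ is Lipschitz in $y$. Since $\|k_\tau\|_{L^1}\preceq\tau^{-\alpha/2}$ is integrable at $0$, pathwise Picard iteration in $C(\mT)$ extends both to adapted global solutions. They satisfy (S2) because $g$ is bounded, as in the first paragraph of the proof of Proposition \ref{p:cons}. The quantity $\liminf_{t\downarrow0}t^{-\mu/2}u(t,0)$ equals $0$ for the first solution and is at least $3c$ for the second. So their laws are mutually singular.
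\end{proof}

\subsection{General drifts}

\begin{proof}[Proof of Theorem \ref{t:sharp}(ii)]
Since $\zeta<\alpha-1$, there is a $\mu<\frac12$ with $\mu(1-\zeta)>1-\alpha/2$. For $j\geq1$, put
$$\phi_j(x):=\pi^{-1/2}\sin(2^jx),\qquad\lambda_j:=4^j,\qquad a_j:=\lambda_j^{-\mu},$$
and define
$$
G(v):=6\sum_{j\geq1}\lambda_j^{1-\alpha/2}a_j\,\vartheta\big(\langle v,\phi_{j+1}\rangle/a_{j+1}\big)\,\phi_j.
$$
As $\sum_j\lambda_j^{1-\alpha/2}a_j^{1-\zeta}<\infty$, the map $G$ is bounded and $\zeta$-H\"older on $L^2(\mT)$.

Let $Z_j:=\langle Z,\phi_j\rangle$. The field $Z+\sum_jY_j\phi_j$ is a mild solution whenever $Y=(Y_j)$ is an adapted fixed point of
$$
(\mathcal TY)_j(t):=6a_j\int_0^t\lambda_j\e^{-\lambda_j(t-s)}\,\vartheta\Big(\frac{Z_{j+1}(s)+Y_{j+1}(s)}{a_{j+1}}\Big)\dif s.
$$
The map $\mathcal T$ preserves order, and $0\leq(\mathcal TY)_j\leq6a_j$. Its iterates started from $(0)_j$ increase to an adapted fixed point $Y^-$. Its iterates started from $(6a_j)_j$ decrease to an adapted fixed point $Y^+$.

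Each $Z_j$ is an Ornstein--Uhlenbeck process with rate $\lambda_j$, so $\mE\sup_{[0,1]}|Z_j|\preceq(j/\lambda_j)^{1/2}$. By the Borel--Cantelli lemma, there is an almost surely finite $j_0$ such that $\sup_{[0,1]}|Z_j|\leq a_j$ for all $j\geq j_0$. The map $\mathcal T$ then preserves each of the following two properties:
\begin{enumerate}[\rm (a)]
\item $Y_j=0$ on $[0,1]$ for all $j\geq j_0$;
\item $Y_j\geq3a_j$ on $[\lambda_j^{-1},1]$ for all $j\geq j_0$.
\end{enumerate}
For (a) this is clear. For (b), the factor $\vartheta$ equals $1$ on $[\lambda_j^{-1}/4,1]$, and $6(1-\e^{-3/4})>3$. Hence $Y^-$ satisfies (a) and $Y^+$ satisfies (b). For all large $j$, the coefficient $\langle u(1),\phi_j\rangle$ is thus at most $a_j$ for one solution and at least $2a_j$ for the other. The two laws are mutually singular.
\end{proof}

\section{Appendix}

\begin{proposition}\label{p:ex}
For every $u_0\in C^\kappa$, equation \eqref{eq:main} has a solution.
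\end{proposition}

\begin{proof}
Let $V^n$ solve \eqref{eq:ref} with $V^n(0)=S_nu_0$, and let $Z^n$ be its stochastic convolution, as in Lemma \ref{l:conv}. For integers $R>\sup_n\|S_nu_0\|_\kappa$, put
$$
\varrho_R^n:=R\wedge\inf\{t:\|V^n(t)\|_\kappa\geq R\}.
$$
By Lemma \ref{l:hol}(b) and \eqref{eq:restart}, $[V^n]_{\kappa,[0,\varrho_R^n]}$ is bounded in terms of $R$ and $[Z^n]_{\kappa,[0,R]}$. So the family
$$
\Big(W,\ \big(V^n(\cdot\wedge\varrho_R^n),\ \varrho_R^n,\ [Z^n]_{\kappa,[0,R]}\big)_R\Big)
$$
is tight, where fields carry the locally uniform topology and $W$ is viewed as a Brownian sheet. By Skorokhod's theorem, we may assume that a subsequence converges almost surely. Let $\varrho_R:=\lim_n\varrho_R^n$ and $\fe:=\sup_R\varrho_R$. The limit fields are consistent. They define a field $u$ on $[0,\fe)$ that satisfies (S2).

We next check (S3). Suppose that $\fe<\infty$. Given $R$, choose a random $R'\geq R$ which, for all $n$, dominates the seminorms of the restarted convolutions \eqref{eq:restart} on $[0,\fe+2]$. By Lemma \ref{l:hol}(b), for large $n$ we have $\|V^n\|_\kappa\leq3KR'$ on $[\varrho_R^n,\varrho_R^n+t_{R'}]$. Hence $\varrho_R<\fe$, and in particular $\fe>0$.

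Suppose in addition that $u(t)$ converges uniformly as $t\uparrow\fe$. Choose $R$ such that $\fe-\varrho_R<1$ and $\|u(t)-u(\varrho_R)\|_\infty\leq\eps_0/2$ on $[\varrho_R,\fe)$. Take an integer $R''>\fe\vee3KR'$. For large $n$, Lemma \ref{l:hol}(a) applies to $V^n$ on $[\varrho_R^n,\varrho_{R''}^n]$. It gives
$$R''=\|V^n(\varrho_{R''}^n)\|_\kappa\leq3KR',$$
a contradiction. This proves (S3).

Finally, take the usual augmentation of the filtration generated by the limit noise, the fields $u(\cdot\wedge\varrho_R)$ and the processes $\cdot\wedge\varrho_R$. Independence of future increments passes to the limit, so the limit noise is a white noise for this filtration. Let $\phi$ be a trigonometric polynomial. For large $n$ we have $S_n\phi=\phi$ and $S_n'\phi=0$, and hence
$$
\dif\langle V^n,\phi\rangle=\Big(\langle\Phi_n(V^n),\phi''\rangle+\langle g_n(V^n),\sL^*\phi\rangle\Big)\dif s+\langle\sigma_n(V^n)^*\phi,\dif W\rangle.
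$$
Stop this identity at $\varrho_R^n$ and let $n\to\infty$. The coefficients are continuous and converge uniformly, so the drift terms converge. The stochastic integrands are bounded and converge almost surely in $L^2(\mR_+\times\mT)$. By approximation with step processes and It\^o's isometry, the stochastic integrals converge in probability. This gives (S1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABOS} D. Addona, D. Bignamini, C. Orrieri and L. Scarpa, Pathwise uniqueness by noise for singular stochastic PDEs. arXiv:2512.17736.

\bibitem{ATW} M. Arnaudon, A. Thalmaier and F.-Y. Wang, Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} {\bf 130} (2006).

\bibitem{BC} V. Bally and L. Caramellino, Convergence and regularity of probability laws by using an interpolation method. \emph{Ann. Probab.} {\bf 45} (2017).

\bibitem{BP} R. F. Bass and E. A. Perkins, Uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs. arXiv:1102.5257.

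\bibitem{BOS} F. Bertacco, C. Orrieri and L. Scarpa, Weak uniqueness by noise for singular stochastic PDEs. arXiv:2308.01642.

\bibitem{BGN} Y. Bruned, M. Gerencs\'er and U. Nadeem, Quasi-generalised KPZ equation. Preprint, 2024.

\bibitem{CHXZ} Z.-Q. Chen, E. Hu, L. Xie and X. Zhang, Heat kernels for non-symmetric diffusion operators with jumps. \emph{J. Differential Equations} {\bf 263} (2017).

\bibitem{DZ} G. Da Prato and J. Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, 2nd ed. Cambridge University Press, 2014.

\bibitem{DGG} K. Dareiotis, M. Gerencs\'er and B. Gess, Porous media equations with multiplicative space-time white noise. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 57} (2021).

\bibitem{FP} N. Fournier and J. Printems, Absolute continuity for some one-dimensional processes. \emph{Bernoulli} {\bf 16} (2010).

\bibitem{GH} M. Gerencs\'er and M. Hairer, A solution theory for quasilinear singular SPDEs. \emph{Comm. Pure Appl. Math.} {\bf 72} (2019).

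\bibitem{H1} Y. Han, Exponential ergodicity of stochastic heat equations with H\"older coefficients. arXiv:2211.08242.

\bibitem{H2} Y. Han, Stochastic heat equation with nondegenerate H\"older diffusion coefficient: uniqueness below the three-fourth threshold. arXiv:2608.01279.

\bibitem{H3} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime. arXiv:2611.07310.

\bibitem{HZ} M. Hofmanov\'a and T. Zhang, Quasilinear parabolic stochastic partial differential equations: existence, uniqueness. \emph{Stochastic Process. Appl.} {\bf 127} (2017).

\bibitem{KS} A. Kulik and M. Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach. \emph{Ann. Probab.} {\bf 48} (2020).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.

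\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang, Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient. arXiv:2611.26544.

\bibitem{MMP} C. Mueller, L. Mytnik and E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\eps$-H\"older diffusion coefficients. \emph{Ann. Probab.} {\bf 42} (2014).

\bibitem{MP} L. Mytnik and E. Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. \emph{Probab. Theory Related Fields} {\bf 149} (2011).

\bibitem{OW1} F. Otto and H. Weber, H\"older regularity for a non-linear parabolic equation driven by space-time white noise. Preprint, 2015.

\bibitem{OW2} F. Otto and H. Weber, Quasilinear SPDEs via rough paths. \emph{Arch. Ration. Mech. Anal.} {\bf 232} (2019).

\bibitem{P1} E. Priola, An optimal regularity result for Kolmogorov equations and weak uniqueness for some critical SPDEs. \emph{Ann. Probab.} {\bf 49} (2021).

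\bibitem{P2} E. Priola, Correction to ``An optimal regularity result for Kolmogorov equations and weak uniqueness for some critical SPDEs''. arXiv:2210.07096.

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{W} J. B. Walsh, An introduction to stochastic partial differential equations. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180. Springer, 1986.

\end{thebibliography}
\end{document}
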